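\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newcommand{\qed}{\hfill\rule{8pt}{8pt}\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\cal F}}
\newcommand{\I}{{\cal I}}
\newcommand{\M}{{\cal M}}
\newcommand{\LL}{{\cal L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\epsilon}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Ind}{{\rm Ind}}
\DeclareMathOperator*{\Res}{Res}

\title{\bf The Kotschick--Morgan Conjecture and the Boundary of Moduli Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the contribution to Donaldson theory of the region of moduli
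space where any number of instantons bubble off from a reducible
connection. On every closed oriented smooth 4-manifold the answer is the
exponential of a characteristic number, whose density is read off from
Nekrasov's partition function on $\R^4$. This gives a closed formula for
all the wall-crossing terms of a manifold with $b_+=1$, whatever its
fundamental group. In particular it proves the conjecture of Kotschick
and Morgan that these terms depend only on the homotopy type, together
with its extension to $b_1>0$.

The proof constructs no gluing maps. It rests on Uhlenbeck compactness
and on the fact that a fixed number of bubbles cannot block arbitrarily
many disjoint necks.
\end{abstract}

\section{Introduction}

Moduli spaces of anti-self-dual (ASD) connections are not compact, and
many questions about Donaldson invariants come down to measuring what
happens near their ends. Groisser and Sadun \cite{GS} made such a
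measurement in models of the end where one instanton bubbles off. They
found that this end supplies a fraction of the simple type relation which
is the same on every 4-manifold. A bubble is a local object, so one
expects similar universality for any number of bubbles. The difficulty is
that bubbles collide. Gluing theory provides a separate chart for each
pattern of collisions, and an integral must then be assembled from
overlapping charts.

The best known form of this expectation concerns manifolds with $b_+=1$.
Their Donaldson invariants jump when the metric crosses a wall, that is,
when a reducible connection with some number $\ell$ of bubbles appears in
the compactified moduli space. Kotschick and Morgan \cite{KoM}
conjectured that, for a simply connected manifold, the jump is a
polynomial in the intersection form and the class of the wall, with
coefficients that depend on the manifold only through its homotopy type.
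Assuming this, G\"ottsche \cite{G} expressed the jump in modular forms,
and G\"ottsche and Zagier \cite{GZ} derived a counterpart for $b_+=1$ of
the structure theory of manifolds of simple type. The same formula comes
out of quantum field theory \cite{MW}, which also predicts the answer when
$b_1>0$ \cite{MM}.

Direct gluing calculations treat $\ell\le2$ \cite{KoM,L}. For algebraic
surfaces there are formulas in terms of Hilbert schemes \cite{EG,FQ,Mo},
which G\"ottsche, Nakajima and Yoshioka \cite{GNY} evaluated using
Nekrasov's partition function. Mu\~noz \cite{Mu} computed the first terms
for irregular surfaces and extended the conjecture to $b_1>0$. For smooth
manifolds with $b_1=0$, Feehan and Leness \cite{FL} deduced the conjecture
from a hypothesis on gluing maps. A proof of the original conjecture by
gluing was also proposed in a preprint of Chen \cite{C}, which to our
knowledge has not been published. We use neither of these works. We
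compute the jump for every $\ell$ and every smooth manifold with $b_+=1$,
with no gluing hypothesis and no restriction on $b_1$.

We need some notation to state the result. Let $X$ be closed, connected
and oriented, with $b_+=1$. Let $E$ be a $U(2)$ bundle, put
$\kappa=c_2(E)-c_1(E)^2/4$, and let $\M$ be the moduli space of
projectively ASD connections on $E$ with fixed determinant. If $\cal P$ is
the universal $SO(3)$ bundle and $\omega$ is a cohomology class of
positive degree on $X$, set
\begin{equation}
\mu(\omega)=-\frac14\int_X p_1({\cal P})\,\omega .
\end{equation}
The Donaldson invariants are the pairings of products of these classes
with $\M$, defined by intersecting geometric representatives
\cite{DK,KrM}. We collect them in the pairing $D(e^\omega)$ of
$\exp\mu(\omega)$ with $\M$. Here $\omega$ is a sum of classes of degrees
1 to 4, and those of odd degree carry odd coefficients from an auxiliary
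exterior algebra.

Let $L_1\oplus L_2$ have the same determinant as $E$, and put
\begin{equation}
\xi=c_1(L_1)-c_1(L_2),\qquad \ell=\kappa+\xi^2/4 .
\end{equation}
Suppose that $\xi^2<0$ and $\ell\geq0$. At isolated times along a generic
path of metrics, the harmonic form representing $\xi$ may be ASD. The
compactified moduli space then contains a set
$T\times\Sym^\ell X$ of reducibles, where $T=H^1(X;\R)/H^1(X;\Z)$. The
{\em wall-crossing term} $\delta_\xi$ is the intersection number of the
geometric representatives with the link of this set in the parametrized
moduli space. The change in $D$ along the path is the sum of these terms
over all crossings and all unordered splittings. (When flat connections
force one to define $D$ on a blow-up of $X$, the sum is taken there.)
The bundles $L_1\otimes L_2^{-1}$ form a line bundle on $T\times X$ with
Chern class
\begin{equation}\label{defc}
c=\xi+2\sum\theta_i\gamma_i ,
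\end{equation}
where $\{\gamma_i\}$ and $\{\theta_i\}$ are dual bases of $H^1(X;\Z)$ and
$H^1(T;\Z)$.

The other ingredient lives on $\R^4$. Let ${\cal U}_\ell$ be the
Uhlenbeck space of framed $SU(2)$ instantons of charge $\ell$, with its
complex orientation. A 3-torus acts on it, rotating $\R^4=\C^2$ with
weights $\e_1,\e_2$ and the framing with weights $\pm u/2$. There is one
fixed point, so after localization the equivariant fundamental class of
${\cal U}_\ell$ is a multiple ${\cal Z}_\ell(\e_1,\e_2,u)$ of that point.
These rational functions are explicit sums over pairs of partitions
\cite{N,NY}. For example ${\cal U}_1=\C^2\times(\C^2/\pm1)$, and
\[
{\cal Z}_1=\frac{2}{\e_1\e_2\left((\e_1+\e_2)^2-u^2\right)} .
\]
The series $\e_1\e_2\log\sum q^\ell{\cal Z}_\ell$ is regular at
$\e_1=\e_2=0$ \cite{NY,NO}. It is invariant under the Weyl group of
$SO(4)$, so up to terms of order four in $\e_1,\e_2$,
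\begin{equation}\label{nek}
\e_1\e_2\log\sum_{\ell\ge0} q^\ell{\cal Z}_\ell
=\F_0(u,q)+\e_1\e_2\,\F_1(u,q)+(\e_1^2+\e_2^2)\,\F_2(u,q).
\end{equation}
Here $\F_0/u^2$, $\F_1$ and $\F_2$ are power series in $q/u^4$, and
$\F_0$ is the instanton part of the Seiberg--Witten prepotential. We write
\[
\F_X=\F_0+e(X)\,\F_1+p_1(X)\,\F_2 ,
\]
and $[q^\ell]$ for the coefficient of $q^\ell$.

\begin{theorem}\label{thmwall}
Let $X$ be any closed connected oriented smooth 4-manifold with $b_+=1$.
For every $\xi$ and $\ell$ as above,
\begin{multline}\label{wall}
\delta_\xi(e^\omega)=\pm\Res_{u=0}\ [q^\ell]\int_T u^{\xi^2+2-b_1}\\
\times\exp\int_X\left(\frac{c^3}{3u}-\frac{(u+c)^2}{4}\,\omega
+\F_X(u+c,\,qe^{\omega})\right).
\end{multline}
\end{theorem}

The sign is the one that occurs in the classical case $\ell=0$. It is
determined by the direction of the crossing, the homology orientation and
the parities of the $c_1(L_i)^2$ \cite{D}. Everything else in
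(\ref{wall}) is determined by the cohomology ring.

\begin{cor}\label{corkm}
The wall-crossing terms are invariants of oriented homotopy type. If
$b_1=0$ and $\omega=\alpha+p\,[{\rm pt}]$ with $\alpha\in H^2(X)$, then,
writing $\vartheta=q\,\partial/\partial q$,
\begin{multline}\label{wall0}
\delta_\xi(e^\omega)=\pm\Res_{u=0}\ [q^\ell]\ u^{\xi^2+2}
\exp\Big(\tfrac12\xi^2\,\partial_u^2\F_0
+(\xi\cdot\alpha)\big(\partial_u\vartheta\F_0-\tfrac u2\big)\\
+\tfrac12\alpha^2\,\vartheta^2\F_0
+p\big(\vartheta\F_0-\tfrac{u^2}4\big)+\chi\F_1+3\sigma\F_2\Big),
\end{multline}
where $\chi$ and $\sigma$ are the Euler characteristic and signature. In
particular the Kotschick--Morgan conjecture is true.
\end{cor}

Thus the results of \cite{G,GZ} that assume the conjecture hold
unconditionally. As a check, take $\ell=1$, $d=1-\xi^2$ and
$a=\xi\cdot\alpha/2$. Then (\ref{wall0}) gives
\[
\delta_\xi(\alpha^d)=\pm\left(d(d-1)\,a^{d-2}\alpha^2
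+(4\chi+6\sigma+2d+6)\,a^d\right),
\]
which is the known one-bubble formula \cite{KoM,FQ}.

Theorem \ref{thmwall} follows from a statement that has nothing to do
with $b_+$. Let $X$ be any closed oriented 4-manifold, $T$ any torus, and
$c\in H^2(T\times X;\Z)$ any class. We shall define a perturbed moduli
space of $\ell$ small instantons on the corresponding family of reducible
backgrounds. It has a circle action with fixed set $T\times\Sym^\ell X$,
and its fundamental class localizes to a class
\[
s_\ell\in H_*(T\times\Sym^\ell X)[u,u^{-1}].
\]
For a {\em weight} $\varpi\in H^{\rm even}(T\times X;\Q)$, let
$\varpi^{(\ell)}$ be the class on $T\times\Sym^\ell X$ whose pullback to
$T\times X^\ell$ is $\prod_i\varpi(x_i)$. Pushing forward to $T$ and using
Poincar\'e duality, put
\begin{equation}\label{defI}
\I(X)=\sum_{\ell\ge0}q^\ell\,{\rm pr}_*\big(s_\ell\cap\varpi^{(\ell)}\big)
\in H^*(T)[u,u^{-1}][[q]].
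\end{equation}

\begin{theorem}\label{thmI}
For all $X$, $c$ and $\varpi$,
\[
\I(X)=\exp\int_X\F_X(u+c,\,q\varpi).
\]
\end{theorem}

We never describe the perturbed moduli space. To define $s_\ell$ it is
enough to know that the space is locally compact and that its strata have
the expected dimensions. Since so little is needed, we are free to deform
the equations drastically wherever there is no bubble. On a neck without
bubbles we can replace them by their linearization, and then rotate two
copies of the neck into one another. Among sufficiently many parallel
necks, one is always available for this. It follows that $\I$ is invariant
under cutting and pasting, and such an invariant is determined by a few
examples.

Several of the ingredients are borrowed. Relaxing the ASD equation by a
finite-dimensional space, with estimates that survive bubbling, goes back
to Taubes \cite{T}. The rotation is a familiar device in relative index
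theory \cite{B}. The passage from cutting and pasting to bordism follows
\cite{KKNO}, and the evaluation of universal series on toric examples
follows \cite{EGL,GNY}.

The paper is arranged as follows. In \S\ref{sectloc} we collect the facts
about localization that we need. In \S\ref{sectpert} we define the
perturbed moduli space and state the main analytic result, Proposition
\ref{propZ}. The cutting and pasting argument is in \S\ref{sectcut}. In
\S\ref{sectmodel} we prove Theorem \ref{thmI} for three model manifolds,
and in \S\ref{sectbord} we deduce the general case. In \S\ref{sectwall}
we return to the true moduli space and prove Theorem \ref{thmwall}. The
proof of Proposition \ref{propZ} occupies \S\ref{sectproof}.

\section{Localizing the Fundamental Class}\label{sectloc}

Coefficients are rational unless indicated. On locally compact spaces we
use \v Cech cohomology and Borel--Moore homology, and $u$ denotes the
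equivariant Euler class of the standard representation of $S^1$.

By a {\em circle space} of dimension $n$ we mean a locally compact
separable metrizable space $Z$ with an $S^1$ action that is free off its
fixed set $S$, together with an invariant open set $Z^\circ$ that is an
oriented $n$-manifold and satisfies $\dim(Z-Z^\circ)\le n-2$. The last
condition implies that the orientation of $Z^\circ$ extends uniquely to a
class $[Z]\in H_n^{S^1}(Z)$. The equivariant homology of $Z-S$ is a shift
of the homology of its quotient, so it is killed by a power of $u$. Hence
\[
H_*(S)[u,u^{-1}]\longrightarrow H_*^{S^1}(Z)[u^{-1}]
\]
is an isomorphism. We let $s(Z)$ be the class that maps to $[Z]$.

\begin{lemma}\label{lemloc}
(a) The class $s(Z)$ is compatible with products and with restriction to
invariant open sets. In particular it depends only on a neighborhood of
$S$.

(b) Let $Z'$ be the zero set of an equivariant section $\sigma$ of an
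oriented equivariant vector bundle on $Z$. Suppose that $Z'$ is a circle
space whose manifold part is cut out transversely in $Z^\circ$. Then
$s(Z')$ is the cap product of $s(Z)$ with the pullback of the Thom class
by $\sigma|_S$.

(c) Let $\lambda\ge0$ be a continuous invariant function with zero set
$S$, smooth on $Z^\circ$. Let $\e>0$ be a regular value such that
$\{\lambda\le\e\}$ is compact and $\dim(\lambda^{-1}(\e)-Z^\circ)\le n-3$.
Put $\Lambda=\lambda^{-1}(\e)/S^1$. Then for $\eta\in H^{n-2}_{S^1}(Z)$,
\[
\langle\eta,[\Lambda]\rangle=\Res_{u=0}\ \langle\eta|_S,s(Z)\rangle .
\]
\end{lemma}

\pf A fundamental class is determined by its restriction to the manifold
part. This gives (a). It also shows that $[Z']$ is the cap product of
$[Z]$ with the pulled-back Thom class, which gives (b).

For (c), form the compact circle space
\[
\hat Z=\{(z,x)\in Z\times\C\mid\lambda(z)+|x|^2=\e\}/S^1 .
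\]
It is the union of $\{\lambda<\e\}$ and $\Lambda$, and its fixed set is
$S\sqcup\Lambda$. The class $\eta$ induces an equivariant class on
$\hat Z$, whose integral vanishes because its degree is less than $n$.
Applying (b) to the section $x$ shows that $\Lambda$ contributes
$-u^{-1}\langle\eta,[\Lambda]\rangle$ to this integral. The remaining
contribution is $\langle\eta|_S,s(Z)\rangle$. \qed

\section{The Perturbed Moduli Space}\label{sectpert}

In this section we define $s_\ell$. Let $X$ be a closed oriented
4-manifold, possibly disconnected, and let $T$ be a closed oriented
manifold of parameters. Let $\LL$ be a Hermitian line bundle on
$T\times X$ with Chern class $c$. Choose a metric on $X$ and a connection
$\Gamma$ on $\LL$, both depending smoothly on the parameter $\tau\in T$.
We do not assume that $\Gamma$ is ASD. The construction applies without
change if $X$ varies in a fiber bundle over $T$, or if we add some real
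parameters.

Put $E_\Gamma=\LL\oplus\C$ and $\g=\mathfrak{su}(E_\Gamma)=\R\oplus\LL$.
For a $U(2)$ bundle $E$ with determinant $\LL$, let $H(E)$ be the real
rank-four bundle of maps $E_\Gamma\to E$ that are real multiples of
determinant-preserving isometries. Thus $H(E_\Gamma)=\R\oplus\g$ is a
bundle of quaternions. A {\em field} of charge $c_2(E)$ is a pair
$(A,\phi)$, where $A$ is a connection on $E$ with determinant $\Gamma$
and $\phi$ is a section of $H(E)$. We write $\nabla$ for the connection
on $H(E)$ induced by $A$ and $\Gamma$, and $F_A$ for the trace-free
curvature. Fields are taken up to gauge transformations of $E$ of
determinant one. The field $(\Gamma,1)$ is the {\em vacuum}.

The purpose of $\phi$ is to compare $A$ with $\Gamma$ without choosing a
gauge. The pair
\begin{equation}
f=(f_1,f_0)=\left({\rm Im}\,\phi^*\nabla\phi,\ \tfrac12(|\phi|^2-1)\right)
\in\Omega^1(\g)\oplus\Omega^0
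\end{equation}
is gauge invariant. Where $\phi\ne0$ it determines the field. Indeed, if
we identify $E$ with $E_\Gamma$ by $\phi/|\phi|$, then $A=\Gamma+a$ with
$a=|\phi|^{-2}f_1$. On that set we define
\begin{align}
\Psi(f)&=\left(\phi^{-1}F_A^+(\phi^*)^{-1}-F_\Gamma^+,\ \
\phi^{-1}\nabla^*\nabla\phi\right)\notag\\
&=\left(|\phi|^{-2}F^+_{\Gamma+a}-F^+_\Gamma,\ \
|\phi|^{-1}\Delta|\phi|+|a|^2+|\phi|^{-2}d_\Gamma^*f_1\right).\label{Psi}
\end{align}
The linearization of $\Psi$ at the vacuum is
\begin{equation}
{\cal D}f=\left(d_\Gamma^+f_1-2f_0F_\Gamma^+,\ \
\Delta f_0+d_\Gamma^*f_1\right).
\end{equation}
This operator is elliptic, of first order in $f_1$ and second order in
$f_0$.

An element $\zeta\in S^1$ acts on fields by composing $\phi$ with
${\rm diag}(\zeta^{-1/2},\zeta^{1/2})$. The sign of the square root is
absorbed by a gauge transformation. The induced action on
$\g=\R\oplus\LL$ has weights 0 and 1, and $\Psi$ and $\cal D$ are
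equivariant.

A {\em stabilization} consists of equivariant vector bundles $V$ and $K$
over $T$, and equivariant linear maps
\[
V\ni v\mapsto(v^+,v^0)\in\Omega^+(\g)\oplus\Omega^0(\R\oplus\g),
\qquad (f,v)\mapsto\Pi(f,v)\in K,
\]
with $\Pi$ given on $f$ by integration against smooth forms, such that
\begin{equation}\label{stab}
(f,v)\longmapsto\left({\cal D}f-(v^+,v^0),\ \Pi(f,v)\right)
\end{equation}
is an isomorphism for each $\tau$. To obtain one, take $V$ large enough
to map onto the cokernel of $\cal D$. Then take $K$ to be the kernel of
the first component of (\ref{stab}), and $\Pi$ the orthogonal projection.

Our equations, for a field and a vector $v\in V$, are
\begin{equation}\label{eq}
F_A^+=\phi\,(F_\Gamma^++v^+)\,\phi^*,\qquad
\nabla^*\nabla\phi=\phi\,v^0,\qquad \Pi(f,v)=0 .
\end{equation}
They make sense even where $\phi$ vanishes. Elsewhere the first two say
that $\Psi(f)=(v^+,v^0)$.

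An {\em ideal solution} of charge $\ell$ is a solution of charge $\ell-j$
together with a point of $\Sym^jX$. Let $Z_\ell$ be the set of these, for
all $\tau$, with the Uhlenbeck topology \cite[\S4.4]{DK}. Thus a sequence
converges if $\tau$ and $v$ converge, the fields converge smoothly up to
gauge away from the ideal points of the limit, and the curvature measures,
with their point masses, converge weakly. As usual this topology is
separable and metrizable. The vacuum, with $v=0$ and $\ell$ ideal points,
gives a closed subset
\[
S=T\times\Sym^\ell X\subset Z_\ell .
\]

\begin{prop}\label{propZ}
A neighborhood of $S$ in $Z_\ell$ is a canonically oriented circle space
of dimension $\dim T+8\ell$, with fixed set $S$. At every solution
underlying a point of this neighborhood, the linearization of (\ref{eq})
with $\tau$ held fixed is surjective.
\end{prop}

We prove this in \S\ref{sectproof}. Granting it, we define
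$s_\ell=s(Z_\ell)$, and we define $\I(X)$ by (\ref{defI}). The constant
term of $\I(X)$ is 1.

\begin{lemma}\label{lemind}
The class $s_\ell$ commutes with restriction to submanifolds of $T$, and
does not depend on the metrics, the connections or the stabilization.
Moreover $\I(X\sqcup X')=\I(X)\,\I(X')$.
\end{lemma}

\pf Every stratum submerses onto $T$, so the first assertion is Lemma
\ref{lemloc}(b). A homotopy of the choices gives a class on
$\R\times S$, whose restrictions to all slices agree. This disposes of
the metric and the connection. It also disposes of $\Pi$, since we may
identify $K$ with the kernel of the first component of (\ref{stab}), and
the projections onto this kernel form a convex set.

Given a second stabilization $V'$, add $V'$ to both $V$ and $K$, letting
it map to zero in $\Omega^+\oplus\Omega^0$ and identically to the new
summand of $K$. This does not change $Z_\ell$. Now turn on the given map
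from $V'$, and then turn off the map from $V$. This is a homotopy between
the two choices.

Finally, with a product stabilization, $Z_\ell(X\sqcup X')$ is near $S$
the union of the fiber products $Z_i(X)\times_TZ_{\ell-i}(X')$. \qed

\section{Cutting and Pasting}\label{sectcut}

In this section we prove that $\I$ is local. Suppose that $X_1$ and $X_2$
are split by a common collar $C=Y\times[0,1]$, so that
$X_i=X_i^-\cup C\cup X_i^+$. Put
\[
X_1'=X_1^-\cup C\cup X_2^+,\qquad X_2'=X_2^-\cup C\cup X_1^+ .
\]
All four manifolds map to the space $\hat X=X_1\cup_CX_2$. We assume that
their line bundles and weights are pulled back from $T\times\hat X$, and
we choose metrics and connections that agree on $C$.

\begin{prop}\label{propcut}
$\I(X_1)\,\I(X_2)=\I(X_1')\,\I(X_2')$.
\end{prop}

\pf Fix $\ell$ and let $n=2\ell+1$. Choose disjoint closed necks
$N_1,\dots,N_n$ in the interior of $C$, each the product of $Y$ with an
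interval, and let $Y_j$ be the middle slice of $N_j$. For
$J\subset\{1,\dots,n\}$, let $X_J$ be obtained from $X_1\sqcup X_2$ by
cutting both copies of $Y_j$ and regluing them crosswise, for each
$j\in J$. Then $X_J$ is $X_1\sqcup X_2$ if $|J|$ is even, and
$X_1'\sqcup X_2'$ if $|J|$ is odd. By Lemma \ref{lemind} it suffices to
show that
\begin{equation}\label{alt}
\sum_J(-1)^{|J|}\,[q^\ell]\,\I(X_J)=0 .
\end{equation}

{\em Step 1: A family of equations.} Add a third manifold $X_3$, a copy
of $X_1$. It carries no ideal points, and its only unknown is a pair $f$
subject to the linear equation ${\cal D}f=(v^+,v^0)$. There are now three
identical sheets over $C$. Choose a smooth path $r:\R\to SO(3)$ which is
the identity for $t\le1$, and which for $t\ge2$ exchanges the first two
sheets and changes the sign of the third. (The third sheet is there only
to make the determinant positive.) Choose a smooth function
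$m:\R\to[0,1]$ supported in $[0,3]$ and equal to 1 on $[1,2]$. Let
$\beta_j$ be a cutoff function supported in the interior of $N_j$ and
equal to 1 near $Y_j$.

For $t=(t_1,\dots,t_n)\in\R^n$ we modify (\ref{eq}) on each neck as
follows.

If $t_j<0$ we change nothing on $N_j$.

If $0\le t_j\le3$ we call $N_j$ {\em active}. We then require that $N_j$
contain no ideal point and no zero of $\phi$, so that the unknown over
$N_j$ is a triple $f$, with one entry for each sheet. On the first two
sheets we impose
\begin{equation}\label{interp}
(1-m(t_j)\beta_j)\,\Psi(f)+m(t_j)\beta_j\,{\cal D}f=(v^+,v^0).
\end{equation}
We also let $f$ jump across $Y_j$. The requirement is that $f$ on the
left and $r(t_j)f$ on the right fit together smoothly, and likewise for
$(v^+,v^0)$. This is consistent with (\ref{interp}). While $r(t_j)$ is
moving, the operator near $Y_j$ is $\cal D$ on every sheet, and this
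commutes with a constant matrix.

If $t_j>3$ we reglue the first two sheets crosswise along $Y_j$ and use
the original equations there. The third sheet keeps its change of sign.

These problems depend smoothly on $t$. Indeed, the spaces of unknowns for
nearby values of $t_j$ are identified by multiplying $f$, on one side of
$Y_j$, by a matrix function close to the identity. The vacuum is always a
solution. The linearizations there form an equivariant elliptic family,
for which we choose a stabilization that is locally independent of $t_j$
outside $[0,3]$. The charge of a field is defined by using $\phi$ to
identify $E$ with $E_\Gamma$ over the active necks.

{\em Step 2: The fixed set.} Choose functions $\beta_j':C\to[0,1]$ with
disjoint supports in the interior of $C$, such that $\beta'_j=1$ on $N_j$.
Choose a proper continuous function $h:(-1,4)\to[0,\infty)$ that vanishes
on $[0,3]$ and is strictly monotone on each side of it. For
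$t\in(-1,4)^n$ and a configuration $x=\{x_1,\dots,x_\ell\}$ in $X_J$,
where $J=\{j\mid t_j>3/2\}$, put
\[
g_j(t,x)=\sum_i\beta_j'(x_i)-h(t_j).
\]
Let $\tilde S$ be the set of $(\tau,t,x)$ such that $g_j<3/4$ for all
$j$. At a point of $\tilde S$ no $x_i$ lies on an active neck. Hence
$\tilde S$ has an evident topology across $t_j=3/2$, and it is a set of
ideal solutions. The map
\[
g:\tilde S\longrightarrow(-\infty,3/4)^n
\]
is proper, because $h$ is proper and the $\Sym^\ell X_J$ are compact.

Proposition \ref{propZ} holds for our family of equations along
$\tilde S$; the proof in \S\ref{sectproof} covers this case. So we have a
localized class $\tilde s$ on $\tilde S$. We also have a class
$\varpi^{(\ell)}$ on $\tilde S$, pulled back from
$T\times\Sym^\ell\hat X$. Push $\tilde s\cap\varpi^{(\ell)}$ forward to
\[
H_*\big(T\times(-\infty,3/4)^n\big)[u,u^{-1}]\cong H_{*-n}(T)[u,u^{-1}].
\]
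The result can be computed by restricting to any open box in
$(-\infty,3/4)^n$.

{\em Step 3: Two boxes.} Over $(1/2,3/4)^n$ the set $\tilde S$ is empty,
since $\sum_jg_j\le\ell<n/2$. So the result is zero.

Over $(-\infty,0)^n$ every $h(t_j)$ is positive, so no neck is active.
This part of $\tilde S$ has one piece for each $J$. On that piece the
equations are those of $X_J$, together with a linear equation on $X_3$,
and they do not depend on $t$. As in Lemma \ref{lemind} we may replace the
stabilization by a product, and then the unknowns on $X_3$ vanish. So on
this piece $\tilde s$ is the restriction of $s_\ell(X_J)\times[\R^n]$.
For fixed $x$, the map $g$ takes the relevant values of $t$
homeomorphically onto $(-\infty,0)^n$. It is decreasing in $t_j$ for
$j\in J$ and increasing otherwise, so it has degree $(-1)^{|J|}$. The
result is therefore the left side of (\ref{alt}). \qed

A single neck gives a second statement, which we need for fiber bundles
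as well as for products.

\begin{prop}\label{propopen}
Suppose that $X_1^-=X_2^-$, with the same line bundle, and let $U$ be its
interior. Then $s_\ell(X_1)$ and $s_\ell(X_2)$ have the same restriction
to $T\times\Sym^\ell U$.
\end{prop}

\pf Use the equations of Step 1 with $n=1$, near the configurations that
lie in the copy of $U$ in $X_1$. We obtain a class on
$\R\times T\times\Sym^\ell U$. Its slices are the restriction of
$s_\ell(X_1)$ for $t<0$, and that of $s_\ell(X_1')=s_\ell(X_2)$ for $t>3$.
\qed

\section{The Model Calculation}\label{sectmodel}

We now compute $\I$ for some manifolds with symmetry. We begin with a
standard fact about spectra.

\begin{lemma}\label{lemspec}
Let $A_i$ be a sequence of ideal connections converging in the Uhlenbeck
sense, and let the metrics and the connections $\Gamma$ converge smoothly.
Then the eigenvalues of $\nabla^*\nabla$ on $H(E_i)$ converge to those of
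the limit. Normalized eigenvectors with bounded eigenvalues subconverge in
$L^2$, and smoothly away from the ideal points.
\end{lemma}

\pf By the Kato and Sobolev inequalities such eigenvectors are bounded in
$L^4$. So none of their $L^2$ norm is lost at the ideal points, and
orthonormal eigenvectors have orthonormal limits. Conversely, eigenvectors
of the limit can be cut off near those points with arbitrarily small
change in the $L^2_1$ norm, and then transplanted to $E_i$. The min-max
principle finishes the proof. \qed

\begin{lemma}\label{lemsphere}
Let $X=\R^4\cup\{\infty\}$ be the round sphere and let $\Gamma$ be
trivial. For a suitable stabilization, neighborhoods of $\Sym^\ell\R^4$
in $Z_\ell$ and in ${\cal U}_\ell$ are isomorphic as circle spaces,
equivariantly for rotations.
\end{lemma}

\pf The cokernel of $\cal D$ consists of the constant quaternions $v^0$,
and its kernel consists of the constant functions $f_0$. Use these as $V$
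and $K$. Right multiplication by an imaginary quaternion is skew and
commutes with $\nabla$, so the second equation in (\ref{eq}) forces $v^0$
to be real. The equations therefore say that $A$ is ASD, and that $\phi$
is an eigenvector with small eigenvalue and with $|\phi|^2$ of mean 1.

By Lemma \ref{lemspec}, near $\Sym^\ell\R^4$ these eigenvectors form a
single orbit of the unit quaternions, and $\phi(\infty)\neq0$. The map
taking $\phi$ to the framing $\phi(\infty)/|\phi(\infty)|$ is thus an
equivariant homeomorphism, smooth on the top stratum. The orientation
defined in \S\ref{sectproof} is the complex one. \qed

\begin{prop}\label{proptoric}
Theorem \ref{thmI} holds for $S^4$, $S^2\times S^2$ and $\C P^2$.
\end{prop}

\pf Each of these manifolds has an action of a 2-torus $G$ with isolated
fixed points, and $c$ and $\varpi$ lift to equivariant classes on
$T\times X$. Apply our constructions to the associated bundles over
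$T\times(\C P^m)^2$, and let $m\to\infty$. By Lemma \ref{lemind} this
lifts $s_\ell$ to a Laurent series in $u^{-1}$ with coefficients in
$H^G_*(T\times\Sym^\ell X)$.

The fixed points of $G$ in $\Sym^\ell X$ are the configurations
$\sum\ell_x\,x$ supported on the fixed points $x$ of $X$. By the
localization theorem, the equivariant version of $\I(X)$ is a sum of
contributions from neighborhoods of these configurations. Let $U$ be a
union of small invariant balls about the points $x$. By Proposition
\ref{propopen}, we may compute the contributions after replacing $X$ by a
disjoint union of spheres, one containing each ball. On the sphere
belonging to $x$ we take the line bundle to be constant, with equivariant
Chern class $c_x$, the restriction of $c$ to $T\times\{x\}$. By Lemma
\ref{lemsphere} the answer is
\[
\prod_x\ \sum_{\ell\geq0}\,(q\varpi_x)^\ell\,
{\cal Z}_\ell(\e_{1,x},\e_{2,x},u+c_x),
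\]
where $\e_{1,x},\e_{2,x}$ are the weights of $T_xX$.

The left side of (\ref{nek}) is a power series in $\e_1\e_2$ and
$\e_1^2+\e_2^2$, and these are the restrictions to a fixed point of the
equivariant classes $e(X)$ and $p_1(X)$. So the logarithm of our product
is the fixed point formula for the integral over $X$ of that power series.
Setting the equivariant parameters equal to zero leaves
$\int_X\F_X(u+c,q\varpi)$. \qed

\section{The Proof of Theorem \ref{thmI}}\label{sectbord}

Let $T$ be a torus, and put
\[
R(X)=\log\I(X)-\int_X\F_X(u+c,q\varpi).
\]
We must show that $R=0$. By Lemma \ref{lemind} and Proposition
\ref{propcut}, $R$ is additive under disjoint union and satisfies
\begin{equation}\label{Rcut}
R(X_1)+R(X_2)=R(X_1')+R(X_2').
\end{equation}

Fix the restriction $y_\emptyset$ of the pair $(c,\varpi)$ to
$T\times\{{\rm pt}\}$, taking it to be the same on all components of $X$.
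The other K\"unneth components of the pair lie in $H^i(X;{\cal Y}_i)$ for
$1\le i\le4$, where
\[
{\cal Y}_i=H^{2-i}(T;\Z)\ \oplus\bigoplus_{j\equiv i\ (2)}H^j(T;\Q).
\]
They are classified by a map from $X$ to the connected space
${\cal K}=\prod K({\cal Y}_i,i)$.

\begin{lemma}
$R(X)$ depends only on the image of $[X]$ in $H_4({\cal K};\Q)$, and is a
linear function of it.
\end{lemma}

\pf Decompose an oriented bordism over $\cal K$ into handles. A handle is
contractible, so we may assume that the map to $\cal K$ is constant on the
handle being attached. Attaching a handle of index $k$ replaces a standard
piece $P$ of the 4-manifold by another standard piece $P'$. By
(\ref{Rcut}) this changes $R$ by
\[
r_k=R(-P\cup P')-R(-P\cup P),
\]
which depends only on $k$. A cancelling pair of handles changes nothing,
so $r_k+r_{k+1}=0$. By Proposition \ref{proptoric}, $r_0=R(S^4)=0$. Hence
all $r_k$ vanish, and $R$ is a homomorphism on $\Omega_4({\cal K})$.
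Rationally this group is the sum of $H_4({\cal K})$ and a line spanned by
$\C P^2$, and $R(\C P^2)=0$. \qed

The group $H_4({\cal K};\Q)$ is spanned by Pontryagin products
$y_1\cdots y_k$ of spherical classes $y_a\in{\cal Y}_{i_a}$, with
$\sum i_a=4$. We show that $R$ vanishes on each product, for every
$y_\emptyset$, by induction on the number of factors of degree one. If
there are none, the product is represented by $S^4$ or $S^2\times S^2$,
and Proposition \ref{proptoric} applies.

For the inductive step we use the 4-torus. Let $\gamma_1,\dots,\gamma_4$
be the standard classes on $X=\R^4/\Z^4$, and let $\gamma_J$ be their
products. Write $(c,\varpi)=\sum_Jy_J\gamma_J$. The image of $[X]$ in
$H_4({\cal K};\Q)$ is
\begin{equation}\label{partitions}
\sum\pm\,y_{J_1}\cdots y_{J_k},
\end{equation}
summed over partitions of $\{1,2,3,4\}$ into nonempty blocks. A class
$\theta\in H^1(T;\Z)$ is a map $T\to\R/\Z$, and we may use it to translate
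the second coordinate of $X$. This is a fiber-preserving diffeomorphism of
$T\times X$, so it does not change $R$. It replaces $\gamma_2$ by
$\gamma_2+\theta$.

Now suppose that $i_1=1$. Since $T$ is a torus, ${\cal Y}_1$ is spanned
by products $\theta y$ with $y\in{\cal Y}_2$, so we may assume that
$y_1=\theta y$. Some other factor has odd degree, say $y_2$. Choose a
partition with $J_1=\{1\}$, $2\in J_2$ and $|J_a|=i_a$, and consider the
data
\[
y_\emptyset+y\,\gamma_1\gamma_2+\sum_{a\ge2}y_a\gamma_{J_a}.
\]
After the translation, (\ref{partitions}) contains the term
$\pm y_1\cdots y_k$. Either before or after, the only other partition
that can contribute has blocks $\{1,2\}$, $J_2-\{2\}$, $J_3,\dots,J_k$,
the second being omitted if it is empty. Since $|J_2|$ is odd, this
partition has fewer singletons, so $R$ vanishes on its term by induction.
Hence $R$ vanishes on $y_1\cdots y_k$. When $J_2=\{2\}$ the translation
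also shifts $y_\emptyset$, but this does no harm, because $y_\emptyset$
was arbitrary. This completes the induction and proves Theorem
\ref{thmI}. \qed

\section{Computing the Wall-Crossing Terms}\label{sectwall}

We return to the setting of Theorem \ref{thmwall}. Let $g_t$ be a generic
path of metrics crossing the wall of $\xi$ at $t=0$. Thus the self-dual
harmonic part of $\xi$ has a simple zero there, and the parametrized
moduli spaces are regular at the irreducible points near
$S=T\times\Sym^\ell X$ \cite[\S4.3]{DK}. We may assume $\dim\M\ge0$, as
otherwise both sides of (\ref{wall}) vanish. There are two things to
identify: the localized class of the true moduli space, and the
restrictions of the $\mu$-classes to $S$.

Tensoring all bundles by $L_2^{-1}$ puts us in the situation of
\S\ref{sectpert}, with $\LL=L_1\otimes L_2^{-1}$ and with parameters
$(t,\tau)$. We take $\Gamma$ to have $g_t$-harmonic curvature. Let $\Ind$
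be the index bundle over $T$ of
\[
d^*_\Gamma\oplus d_\Gamma^+:\Omega^1(\LL)\to\Omega^0(\LL)\oplus\Omega^+(\LL),
\]
on which the circle acts with weight one. By the index theorem for
families,
\[
{\rm ch}(\Ind)=-2\int_Xe^c-\tfrac12(\chi+\sigma).
\]
Its rank is $N=-\xi^2-2+b_1$. Fourfold cup products vanish on $H^1(X)$,
since otherwise the twofold products would span a subspace of $H^2(X)$
with $b_+=3$. So $\int_Xc^4=0$, and the equivariant Euler class is given
by
\begin{equation}\label{euler}
e(\Ind)^{-1}=u^{-N}\exp\int_X\frac{c^3}{3u}.
\end{equation}

\begin{lemma}\label{lemtrue}
A neighborhood of $S$ in the compactified parametrized moduli space is the
quotient of a circle space $\tilde\M$ with fixed set $S$, and
\[
s(\tilde\M)=\pm\,s_\ell\cap e(\Ind)^{-1}.
\]
\end{lemma}

\pf We choose a stabilization $V=V_0\oplus V_1$, $K=K_0\oplus K_1$,
$\Pi=\Pi_0\oplus\Pi_1$, split according to weight. In weight zero, let
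$V_0$ consist of the harmonic self-dual forms $v^+$ and the parallel
sections $v^0\in\R\oplus i\R$. Let $\Pi_0$ take the mean of $f_0$ and the
harmonic part of the weight zero component of $f_1$. In weight one we can
take $v^0=0$, because $\LL$ has no parallel sections. Then
$K_1-V_1=\Ind$.

Let $Z^\sharp$ be the space obtained by dropping the equation $\Pi_1=0$.
Near its fixed set it is again a circle space, and $\Pi_1$ is transverse
to zero on all its strata (see the end of \S\ref{sectproof}). Since
$F_\Gamma^+$ is harmonic, we may regard $\sigma=F_\Gamma^++v^+$ as a
section of $H^+\oplus V_1$ over $Z^\sharp$. Let $\tilde\M$ be its zero
set.

Right multiplication by $i$ makes $H(E)$ a complex bundle, on which
$\nabla^*\nabla$ is Hermitian. A point of $\tilde\M$ therefore consists of
an ideal $g_t$-ASD connection $A$, a point $\tau$, and a normalized
eigenvector $\phi$ with small eigenvalue, such that the harmonic part of
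$f_1$ vanishes. Suppose that $A$ is close to the reducible with parameter
$\tau_0$. By Lemma \ref{lemspec}, for $\tau$ near $\tau_0$ there is just
one small eigenvalue $\lambda(\tau)$, and it is simple over $\C$. Varying
$\tau$ adds an imaginary harmonic 1-form to $\nabla$, so the harmonic part
of $f_1$ is a constant multiple of the gradient of $\lambda$.

This perturbation is bounded independently of $A$, and the spectral gap
is uniform. Hence $\lambda$ extends, with a uniform bound, to a
holomorphic function on a fixed complex neighborhood of $\tau_0$. It
follows that $\lambda$ converges in $C^2$ as $A$ approaches the reducible.
The limiting function has a nondegenerate minimum at $\tau_0$, with
Hessian a multiple of the $L^2$ metric on harmonic forms. So $A$
determines $\tau$ continuously, and it determines $\phi$ up to the circle
action. This identifies $\tilde\M/S^1$ with a neighborhood of $S$ in the
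moduli space.

The same nondegeneracy shows that, for fixed $A$, the equations for
$(\tau,\phi,v^0)$ are transverse. Hence $\sigma$ is transverse to zero on
a stratum wherever the parametrized ASD equation is regular, and in
particular off $S$. We have $\dim\tilde\M=\dim\M+2=b_1+8\ell+2N$, so $S$
has codimension $4\ell+2N$. This is at least 2. Indeed $N\ge-1$ always,
while $\ell=0$ and $N\le0$ would force $b_1\le1$ and $\dim\M<0$. Thus
$\tilde\M$ is a circle space.

Now apply Lemma \ref{lemloc}(b) twice. The section $\Pi_1$ gives
$s(Z_\ell)=s(Z^\sharp)\cap e(K_1)$. On the fixed set of $Z^\sharp$ the
section $\sigma$ equals $F_\Gamma^+$, which cuts out $t=0$ transversely.
So $s(\tilde\M)$ is the restriction to $t=0$ of
$\pm s(Z^\sharp)\cap e(V_1)$. These two identities give the formula.

Donaldson's orientations of the moduli spaces of different charges are
related by excision, with the complex orientation on the added instantons
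(\cite{D}, \cite[\S7.1]{DK}). We orient $Z_\ell$ by the same rule, so the
sign is the same as for $\ell=0$. \qed

The eigenvalue $\lambda$ is a continuous function on $\tilde\M$, smooth on
strata, which vanishes exactly on $S$. We take the link to be
$\Lambda=\lambda^{-1}(\e)/S^1$ for a small generic $\e$. Since $S$ is a
compact polyhedron, there is an invariant retraction $\rho$ of a
neighborhood onto $S$, compatible with the projection to $T$. Use it to
extend the class
\begin{equation}\label{mubar}
\b\mu(\omega)=-\frac14\int_X(u+c)^2\,\omega+\sum_{i=1}^\ell\omega(x_i)
\ \in\ H^*(S)[u]
\end{equation}
to an equivariant class on this neighborhood, and hence to a class on
$\Lambda$.

\begin{lemma}\label{lemmu}
Let $\Sigma$ be a cycle Poincar\'e dual to $\omega$, let $\nu$ be a closed
neighborhood of $\Sigma$, and let $\Lambda_\nu\subset\Lambda$ be the open
set on which no ideal point lies in $\nu$. If $\e$ is small, then
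$\b\mu(\omega)=\mu(\omega)$ in $H^*(\Lambda_\nu)$.
\end{lemma}

\pf Let $O_\delta\subset\Lambda\times X$ be the open set of $(z,x)$ such
that $x$ is at distance less than $\delta$ from the configuration
$\rho(z)$. Given $\delta$, we take $\e$ so small that all ideal points and
zeros of $\phi$ lie in $O_{\delta/2}$, and that the charge in each
component of a fiber of $O_\delta$ is the number of points of $\rho(z)$ in
it. This is possible by the definition of the topology and the compactness
of $S$.

On $\Lambda_\nu\times\nu$ the universal bundle is defined, and outside
$O_{\delta/2}$ it is identified by $\phi$ with the reducible one. So
$-\frac14p_1({\cal P})+\frac14(u+c)^2$ lifts to a class supported in
$O_\delta$. The graph of $\rho$, counted with multiplicities, is dual to
another such class, whose slant product with $\Sigma$ is the last term of
(\ref{mubar}). Let $\eta$ be the difference of these two classes. It has
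degree four, and it has integral zero on each component of a fiber of
$O_\delta$ that lies inside $\nu$. We must show that $\eta$ vanishes on
$\Lambda_\nu\times\Sigma$.

There is a constant $C$, depending only on $\ell$, such that for small
$\delta$ the $\delta$-neighborhood of $\ell$ points is contained in a
disjoint union of balls, which in turn lies in their
$C\delta$-neighborhood. (Merge overlapping balls until none overlap.) Put
$\delta_k=C^k\delta$, and choose closed neighborhoods
$\nu=\nu_0\supset\dots\supset\nu_5$ of $\Sigma$, each in the interior of
the one before. Consider the maps from the cohomology of
$\Lambda_\nu\times\nu_k$ with supports in $O_{\delta_k}$ to that of
$\Lambda_\nu\times\nu_{k+1}$ with supports in $O_{\delta_{k+1}}$.

If $\delta$ is small, then on each fiber over $\Lambda_\nu$ such a map
factors through the compactly supported cohomology of a disjoint union of
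balls, namely those of the above balls that meet $\nu_{k+1}$. It is
therefore zero on the fibers in degrees less than four. In degree four the
first map kills the restriction of $\eta$ to every fiber. So each map
raises the Leray filtration of $\eta$ by at least one, and after five maps
$\eta$ is zero. \qed

\noindent{\bf Proof of Theorem \ref{thmwall}}: Consider a product of
classes $\mu(\omega_i)$ of total degree $\dim\M$. Its geometric
representatives ${\cal V}_i$ are defined by restricting connections to
neighborhoods $\nu_i$ of cycles in general position. Thus ${\cal V}_i$ is
closed in $\Lambda_{\nu_i}$, and is dual there to $\mu(\omega_i)$. By
Lemma \ref{lemmu}, $\b\mu(\omega_i)$ lifts to a class supported on
${\cal V}_i\cup(\Lambda-\Lambda_{\nu_i})$, which restricts on
$\Lambda_{\nu_i}$ to the dual class of ${\cal V}_i$.

The dimension count that defines the Donaldson invariants
(\cite[\S9.2]{DK}, \cite{KrM}) shows that these supports have no common
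point in a lower stratum. Their intersection is the finite set
$\Lambda\cap\bigcap{\cal V}_i$ in the top stratum, whose signed count is
the wall-crossing term. Hence that term equals
$\langle\prod\b\mu(\omega_i),[\Lambda]\rangle$. By Lemmas
\ref{lemloc}(c) and \ref{lemtrue},
\[
\delta_\xi(e^\omega)=\pm\Res_{u=0}\
\big\langle e(\Ind)^{-1}\exp\b\mu(\omega),\ s_\ell\big\rangle .
\]
The exponential of the last term of (\ref{mubar}) is $\varpi^{(\ell)}$
with $\varpi=e^\omega$. We regard the odd coefficients in $\omega$ as
classes on an extra torus factor of $T$. Theorem \ref{thmI} and
(\ref{euler}) now give (\ref{wall}). \qed

Corollary \ref{corkm} follows by expanding the integral over $X$, using
$\int_Xe(X)=\chi$ and $\int_Xp_1(X)=3\sigma$.

\section{The Proof of Proposition \ref{propZ}}\label{sectproof}

We treat the equations (\ref{eq}) and the modified equations of
\S\ref{sectcut} together. Fix a point $z$ of $S$ (or of $\tilde S$). Let
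$U$ be a union of small disjoint balls centered at its ideal points, and
let $U'$ be the union of the concentric balls of twice the radius. We take
these so small that they are still disjoint and miss the active necks. For
nearby parameters the first two equations on $U'$ are then those of
(\ref{eq}). Below, $C$ denotes a constant independent of the solution.

\medskip
\noindent{\em Step 1: Local compactness.} Consider the ideal solutions
with parameters near those of $z$, with $|v|<1$, with all ideal points in
$U$, and with $f$ small in $C^2$ outside $U$. They form a neighborhood of
$z$. We show that any sequence in it has a subsequence converging to an
ideal solution.

By (\ref{Psi}), the principal part of each component of $\Psi$ is a
positive multiple of the corresponding one for $\cal D$. So
(\ref{interp}) is elliptic, and we have smooth subconvergence outside the
closure of $U$.

On $U'$, Kato's inequality gives $\Delta|\phi|\le C|\phi|$. The balls are
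small and $|\phi|$ is close to 1 on their boundaries, so the maximum
principle and (\ref{eq}) give
\begin{equation}\label{bounds}
|\phi|\le C,\qquad |F_A^+|\le C .
\end{equation}
The Chern--Weil formula then bounds the energy of $A$ and the number of
ideal points. Next, multiply the identity
$\frac12\Delta|\phi|^2+|\nabla\phi|^2=\langle\phi v^0,\phi\rangle$ by
$b^2$, where $b$ is any Lipschitz function with compact support in $U'$,
and integrate by parts. Using (\ref{bounds}) and absorbing the cross term,
we find
\begin{equation}\label{hardy}
\int|\nabla\phi|^2\,b^2\le C\int\left(|db|^2+b^2\right).
\end{equation}
In particular $\nabla\phi$ is bounded in $L^2$.

The usual compactness argument \cite[\S4.4]{DK} now applies. After passing
to a subsequence, every point outside a finite set lies in a ball of small
energy, on which there are Coulomb gauges \cite{U1}. In these gauges the
bound on $F_A^+$ gives local $L^p_1$ bounds on $A$. The equations are
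elliptic for $(A,\phi)$, so we obtain smooth convergence off the finite
set.

The limiting connection has finite energy, so it extends over each
puncture as an $L^2_1$ connection in Coulomb gauge \cite{U2}. Its
self-dual curvature is bounded, so it is in $L^p_1$ for all $p$. The
limiting $\phi$ is bounded and has derivative in $L^2$, so it is a weak
solution across the punctures. Elliptic regularity makes the pair smooth.
The equation $\Pi=0$ passes to the limit, because $f$ is bounded in $L^2$
and converges off a finite set. Finally, by (\ref{bounds}) no self-dual
curvature concentrates, so the energy lost at each puncture is $8\pi^2$
times the charge lost there. The limit is therefore an ideal solution.

\medskip
\noindent{\em Step 2: Surjectivity.} Suppose that the linearization fails
to be surjective along a sequence converging to $z$. Write
$\Phi=F_\Gamma^++v^+$. In the direction $(a,\psi,\dot v)$, the
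linearizations of the three equations (\ref{eq}) are
\begin{gather*}
d_A^+a-\psi\Phi\phi^*-\phi\Phi\psi^*-\phi\dot v^+\phi^*,\\
\nabla^*\nabla\psi+\nabla^*(a\phi)+a^*\nabla\phi-\psi v^0-\phi\dot v^0,\\
\Pi\Big(\big({\rm Im}(\psi^*\nabla\phi+\phi^*\nabla\psi+\phi^*a\phi),\
\langle\phi,\psi\rangle\big),\ \dot v\Big).
\end{gather*}
For each term of the sequence choose a triple $(\eta,\zeta,k)$ orthogonal
to the image, with
\[
\|\eta\|_2+\|\zeta\|_2+|k|=1 .
\]
The forms $\eta$ and $\zeta$ are smooth by elliptic regularity. Varying
$\psi$ and $a$ on $U'$, and using (\ref{bounds}), we obtain
\begin{align}
|\nabla^*\nabla\zeta|&\le C\left(|\eta|+|\zeta|+1+|\nabla\phi|\right),
\label{adj1}\\
|d_A^*\eta|&\le C\left(|\nabla\zeta|+|\nabla\phi||\zeta|+1\right).
\label{adj2}
\end{align}
We estimate on compact subsets of $U'$. The right side of (\ref{adj1}) is
bounded in $L^2$, so $\nabla\zeta$ is bounded in $L^2$. Apply
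(\ref{hardy}) with $b$ equal to $|\zeta|$ times a cutoff function. This
bounds $|\nabla\phi||\zeta|$ in $L^2$, and then (\ref{adj2}) bounds
$d_A^*\eta$. The Weitzenb\"ock formula on self-dual forms involves only
the Riemannian curvature and $F_A^+$, which is bounded. So $\nabla_A\eta$
is bounded in $L^2$ as well. By the Kato and Sobolev inequalities, $\eta$
and $\zeta$ are bounded in $L^4$.

Away from the ideal points of $z$ the coefficients of the adjoint
equations converge smoothly, so a subsequence of the triples converges
there. By the $L^4$ bound no $L^2$ norm is lost at those points, and the
limit is nonzero. It lies in $L^2_1$, so it satisfies the adjoint
equations of the vacuum across the points. The orthogonality conditions
that come from varying $v$ pass to the limit too. We have found a nonzero
element of the cokernel of (\ref{stab}), which is impossible.

The gauge group acts freely near $S$, since $\phi$ does not vanish
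identically on any component. By excision, the index of the gauge-fixed
linearization exceeds that of (\ref{stab}) by eight times the charge.
Hence the solutions of charge $\ell-j$ that occur near $S$ form a manifold
of dimension $8(\ell-j)$ over the parameter space. The stratum with $j$
ideal points therefore has codimension $4j$.

\medskip
\noindent{\em Step 3: The fixed set.} In a sequence converging to $z$,
charge can only be lost, so the underlying solutions eventually have
nonnegative charge. If their charge is zero they converge smoothly. They
are then eventually equal to the vacuum, by the inverse function theorem
applied to (\ref{stab}).

A solution fixed by an element $\zeta\ne1$ of the circle has a non-central
parallel automorphism, so $A$ is abelian on $U'$. The curvature of such a
connection is a closed 2-form, bounded in $L^2$, with bounded self-dual
part. It is therefore locally bounded in $L^p$ for all $p$, and cannot
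concentrate. So near $S$ such a solution has charge zero and is the
vacuum. Thus the action is free off $S$.

\medskip
\noindent{\em Step 4: Orientation.} Outside $U$, the linearization at a
solution near $z$ is close to the linearization at the vacuum, and the
latter is invertible. By the excision principle for determinant lines
\cite[\S7.1]{DK}, the orientation line of the top stratum over the
parameter space is the relative determinant line of the two operators.
This depends only on the field over $U'$.

Removing the lower order terms splits the gauge-fixed operator into
$d_A^*\oplus d_A^+$ and $\nabla^*\nabla$. The second is self-adjoint, so
its determinant line is canonically oriented. A positively oriented
orthogonal almost complex structure on $U'$ makes the symbol of the first
complex linear, and so orients its relative determinant line. On a union
of balls such structures form a connected space, and the result is
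unchanged if we enlarge or merge the balls. We thus obtain a well-defined
orientation, which varies continuously with the solution and with all the
parameters. This completes the proof of Proposition \ref{propZ}. \qed

The estimates in Steps 1 and 2 make no use of the equation $\Pi=0$. They
therefore apply to the space $Z^\sharp$ of \S\ref{sectwall}, and show that
$\Pi_1$ is a submersion on each of its strata. Step 4 and the complex
orientation of $K_1$ orient its top stratum. The circle acts freely where
$\Pi_1\ne0$, since $K_1$ has weight one. So $Z^\sharp$ is a circle space
near its fixed set, as claimed in the proof of Lemma \ref{lemtrue}.

\end{document}
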